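\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3.2cm,vmargin=2.2cm]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\muti}[2]{\mathbf{I}(#1:#2)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{\bf On the most informative function over arbitrary alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $Y$ have independent coordinates with arbitrary laws, and form $X$ by resampling each coordinate with probability $\delta$. We prove that every finite-valued function $C$ of $Y$ satisfies
\[\muti{C}{X}\le\muti{C}{C^\circ},\]
where $C^\circ$ is $C$ itself resampled with probability $\delta$. Functions of one coordinate attain equality. This proves the continuous conjecture of Kramer and Saglam, and extends the Courtade--Kumar inequality to all product measures, all output alphabets and all output distributions.
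\end{abstract}

\section{Introduction}

Let $Y=(Y_1,\dots,Y_n)$ have independent coordinates with values in arbitrary probability spaces. Independently for each $i$, let $X_i$ equal $Y_i$ with probability $\rho=1-\delta$, and otherwise let it be a fresh sample from the law of $Y_i$. Which summary of $Y$ says the most about $X$?

For uniform bits and a one-bit summary, Courtade and Kumar \cite{CK} conjectured that a single coordinate is best. This was proved in 2026 \cite{Chen,KS,KT,MB,OAI2}. Kramer and Saglam \cite[Conjecture 1.2]{KS} then proposed a stronger statement: when $Y$ is uniform on $[0,1]^n$, thresholding one coordinate is optimal among bits of each given mean. We prove this, and we remove the restriction to bits.

Given a random variable $C$, let $C^\circ$ equal $C$ with probability $\rho$ and an independent copy of $C$ otherwise.

\begin{theorem}\label{thm:main}
Let $C$ take finitely many values and be computed from $Y$, possibly with private randomness. For every $\delta\in[0,1]$,
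\[\muti{C}{X}\le\muti{C}{C^\circ},\]
with equality when $C$ is a function of one coordinate.
\end{theorem}

The right side depends only on $\delta$ and the law of $C$. On $[0,1]^n$ every law is realized by a function of $Y_1$, so the bound is sharp for every output distribution. Binary $C$ and $\delta=2p$ give the Kramer--Saglam conjecture. Maximizing over the law gives the next statement.

\begin{corollary}\label{cor:qary}
If $C$ takes at most $q\ge2$ values and $p=\delta(1-1/q)$, then
\[\muti{C}{X}\le\log q-\mathrm H_2(p)-p\log(q-1).\]
In particular, for every $q$ and $\delta$, a coordinate is a most informative $q$-valued function of a uniform $q$-ary string sent through the $q$-ary symmetric channel.
\end{corollary}

Already for $q=2$, this shows that the Courtade--Kumar bound $1-\mathrm H_2(\delta/2)$ holds on every product space.

Theorem \ref{thm:main} holds separately for each value of $C$. Write $Tf(x)=\E[f(Y)\mid X=x]$ and $\Phi(x)=x\ln x$, and set
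\[G(\mu)=\mu\,\Phi(\rho+\delta\mu)+(1-\mu)\,\Phi(\delta\mu).\]

\begin{theorem}\label{thm:ent}
Every measurable $f$ with values in $[0,1]$ and mean $\mu$ satisfies $\E\,\Phi(Tf)\le G(\mu)$.
\end{theorem}

\subsection{Comparison with earlier bounds}

On a general product space, strong data processing \cite{AG} gives $\muti{C}{X}\le\rho\,\mathrm H(C)$. This is the information a function of one coordinate would carry if the observer knew which coordinates had been resampled.

The sharp bounds of \cite{Chen,KS,KT,MB,OAI2} concern uniform input bits and one output bit. Kramer and Saglam show that the mean-dependent bound driving their induction is false on $[0,1]^n$. In Gaussian space, half-spaces are optimal at each mean \cite{KOW}.

Coding-based summaries of uniform bits can beat $k$ coordinates when $k\ge8$ \cite{CT,MB}. This is consistent with Corollary \ref{cor:qary}, where the benchmark is one coordinate with $2^k$ values.

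\subsection{Related work}

Recent strengthenings on the uniform cube include the Hellinger inequality \cite{OAI1} and the symmetric stability inequalities of \cite{JMW}. The closest to Theorem \ref{thm:ent} is due to Yu \cite{Yu}, who uses \cite{OAI1} to obtain it for balanced functions of uniform bits.

We use the sorting reduction of \cite{CK}. Differentiating in the noise is the approach of \cite{CGN,Chen,KT,MB}, and \cite{MB} argues at the correlation where a supposed violation is largest. Our main step is to maximize the violation over the \emph{product measure} as well. This turns the problem into an inequality on the level-one coefficients of $f$, of the kind studied in \cite{FKN,JOW}. To prove that inequality we adapt the Stein--Chen identity \cite{Stein}, comparison with Poisson jumps as in \cite{Bentkus}, and a counting bound in the spirit of \cite{CE}.

\subsection{The Tsallis case}

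Li and M\'edard \cite{LM} conjectured that dictators maximize $\E(Tf)^s$ for $1\le s\le2$ among balanced functions of uniform bits, and Yu \cite{Yu} proved it. A sign-change argument, related to those of \cite{BO,Yu}, gives the statement at every mean on every product space.

\begin{corollary}\label{cor:power}
For $f$ as in Theorem \ref{thm:ent} and $1\le s\le2$,
\[\E(Tf)^s\le\mu(\rho+\delta\mu)^s+(1-\mu)(\delta\mu)^s.\]
\end{corollary}

For $0<s<1$ the analogous claim is the reverse inequality, and it fails for every $0<\delta<1$. As $\mu\to0$, the right side is asymptotic to $(\delta\mu)^s$. The conjunction of two one-coordinate events of probability $\sqrt\mu$ gives $\E(Tf)^s\sim(\delta^2\mu)^s$. So Shannon entropy is the lowest order at which the theorem holds.

\section{Preliminaries}\label{sec:prelim}

We write $\mathrm H_2$ for binary entropy and $D(x\|y)=x\ln(x/y)-x+y$. The function $D$ is jointly convex. Decimals denote exact rational numbers. For $0<\mu,\rho<1$, put
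\[\nu=1-\mu,\quad V=\mu\nu,\quad a=\delta\mu,\quad b=\rho+\delta\mu,\quad k=\delta/\rho,\quad L=\ln(b/a).\]
For $\mu<m\le1$, put $d=m-\mu$ and
\[
N(m)=\int_\mu^m\frac{m(m-x)}{x(1+kx)(m+kx)}\,dx,\qquad
\Gamma(m)=\frac{Ld^2}{N(m)},\qquad R(m)=1+\frac{1-m}{\Gamma(m)}.
\]
We read $d^2R(m)$ as zero when $d=0$. Call $m>\mu$ \emph{feasible} if
\begin{equation}\label{eq:feasible}
d\ln(1+\rho d/\mu)\le Ld^2R(m).
\end{equation}

The next two lemmas are proved in Appendices \ref{app:rest} and \ref{app:gamma}.

\begin{lemma}\label{lem:reduce}
It suffices to prove Theorem \ref{thm:ent} for increasing $\{0,1\}$-valued functions on products of finite ordered sets.
\end{lemma}

\begin{lemma}\label{lem:gamma}
The function $\Gamma=\Gamma(m)$ has the following properties.
\begin{enumerate}
\item If $m\ge1/10$, or if $\mu\ge1/36$ and $m$ is feasible, then $\Gamma\ge d+4.82\mu^{5/7}$.
\item Let $1/36\le\mu\le0.08$. Then $\Gamma-d-6(\mu-1/36)$ is at least $0.47$, $0.549$, $0.618$ when $m$ is at least $1/4$, $1/2$, $4/5$, respectively.
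\item Let $m\ge1/5$. If $\mu\le1/36$, then $\Gamma\ge d+2.55\sqrt\mu$. If $\mu\le1/324$, then $\Gamma\ge d+5.11\sqrt\mu\,(\sqrt\mu+0.447)$.
\item Let $m$ be feasible, and let $k\le1$ or $k\mu\ge1/4$. Then $\Gamma\ge m+(\mu/m)^{2/5}/1.103$. If $\mu\le1/324$, then also $\Gamma\ge m+0.143(324\mu)^{1/5}$.
\item If $\mu\le1/36$, $k\ge1$ and $k\mu\le1/4$, then every feasible $m$ exceeds $1/5$.
\end{enumerate}
\end{lemma}

\section{The proof}\label{sec:proof}

Let $f$ be increasing and $\{0,1\}$-valued, and let $Y_i$ have law $\pi_i$ with full support on a finite set $\{1,2,\dots\}$. Write $m_i=\E[f\mid Y_i]$.

A \emph{jump} replaces one factor $\pi_i$ by another probability measure $\pi'$ on the same set. We denote the new mean of $f$ by $m=\mu+d$. The \emph{direction} of the jump is $\chi=\pi'/\pi_i-1$, and its \emph{rate} is $\lambda=1/\E\chi^2$. A system of jumps is \emph{complete} if, for each $i$, its directions form an orthogonal basis of the mean-zero functions of $Y_i$. Parseval's identity for coordinate $i$ then reads
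\begin{equation}\label{eq:parseval}
\sum\lambda\,(\E_{\pi'}g-\E g)(\E_{\pi'}h-\E h)=\Cov(g,h).
\end{equation}
Summing over all coordinates and using Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum\lambda d^2=\sum_i\Var m_i\le V.
\end{equation}

The \emph{upward jumps} replace $Y_i$ by $\max(Y_i,j)$, for $j\ge2$. Put $\Pi_j=\Pr[Y_i\le j]$. The direction of such a jump equals $-1$ below $j$, equals $\Pi_{j-1}/\pi_i(j)$ at $j$, and vanishes above $j$. So the upward jumps form a complete system, with rates $1/\Pi_{j-1}-1/\Pi_j$. Their sizes $d$ are nonnegative and nondecreasing in $j$.

We show that an extremal counterexample must satisfy
\begin{equation}\label{eq:star}\tag{$\star$}
\sum\lambda d^2R(m)>V,
\end{equation}
and then strengthen \eqref{eq:bessel} enough to contradict this.

\begin{lemma}\label{lem:max}
If Theorem \ref{thm:ent} fails, then there are $f$, $\pi$ as above and $\rho$, with $0<\mu,\rho<1$, such that:
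\begin{enumerate}
\item every complete system of jumps with all $d\ge0$ satisfies \eqref{eq:star};
\item every upward jump with $d>0$ has feasible $m$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:level}
The two conclusions of Lemma \ref{lem:max} cannot both hold.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ent}]
The two lemmas give Theorem \ref{thm:ent}. Apply it to $f_c(y)=\Pr[C=c\mid Y=y]$, with mean $\mu_c$. In nats,
\[\muti{C}{X}=\sum_c\bigl(\E\Phi(Tf_c)-\Phi(\mu_c)\bigr)\le\sum_c\bigl(G(\mu_c)-\Phi(\mu_c)\bigr)=\muti{C}{C^\circ}.\]
If $C$ is a function of one coordinate, then $Tf_c=\rho f_c+\delta\mu_c$, and equality holds.
\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of Lemma \ref{lem:max}]
Fix a counterexample $f$ as in Lemma \ref{lem:reduce}, and write $J=\E\Phi(Tf)$. For a small $\varepsilon>0$, the continuous function $J-G(\mu)-\varepsilon\rho$ has a positive maximum over all product measures $\pi$ and all $\rho\in[0,1]$. We work at a maximizer and delete the symbols of probability zero. Since $J=G(\mu)$ when $\rho$ or $\mu$ lies in $\{0,1\}$, we have $0<\mu,\rho<1$. Hence $Tf>0$, and stationarity in $\rho$ gives
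\begin{equation}\label{eq:rho}
\partial_\rho J=\partial_\rho G+\varepsilon>LV.
\end{equation}

Fix a coordinate $i$. Let $u_j$ be the result of applying the noise on the other coordinates to the section of $f$ at $Y_i=j$. Put $u=\sum_j\pi_i(j)u_j$. The section of $Tf$ at $j$ is then $U_j=\rho u_j+\delta u$. For a jump $\pi'$ of this coordinate, put $u'=\sum_j\pi'(j)u_j$ and
\[P(\pi')=\E\Bigl[(u'-u)\sum_j\bigl(\pi'(j)-\pi_i(j)\bigr)\ln U_j\Bigr],\]
where the expectation is over the other coordinates. Coordinate $i$ contributes $\E\sum_j\pi_i(j)(u_j-u)\ln U_j$ to $\partial_\rho J$. By \eqref{eq:parseval}, every complete system therefore satisfies
\begin{equation}\label{eq:sum}
\sum\lambda P(\pi')=\partial_\rho J.
\end{equation}

A jump adds $e=\delta(u'-u)$ to every $U_j$. Subtracting from the change in $J$ its derivative in the direction $\pi'-\pi_i$ leaves exactly
\begin{equation}\label{eq:remJ}
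\delta P(\pi')+\E\sum_j\pi'(j)D(U_j+e\|U_j)\ \ge\ \delta P(\pi')+D(m\|\rho m+\delta\mu),
\end{equation}
where the inequality is Jensen's. The corresponding remainder for $G$ is
\begin{equation}\label{eq:remG}
G(m)-G(\mu)-G'(\mu)d=\delta Ld^2+mD(b+\delta d\|b)+(1-m)D(a+\delta d\|a).
\end{equation}
The two derivatives agree, because $\pi_i$ is an interior maximizer on its support. Also, the jump cannot increase $J-G$. Thus \eqref{eq:remJ} is at most \eqref{eq:remG}.

To evaluate the three divergences, apply
\[D(y+\delta d\|y)=\delta^2\int_\mu^m\frac{m-x}{y+\delta(x-\mu)}\,dx\]
with $y=b$, $y=a$ and $y=\rho m+\delta\mu$. Since
\[\frac m{\rho+\delta x}+\frac{1-m}{\delta x}-\frac1{\rho m+\delta x}=\frac{m(1-m)}{\delta x(1+kx)(m+kx)},\]
we obtain
\begin{equation}\label{eq:upper}
P(\pi')\le Ld^2+(1-m)N(m)=Ld^2R(m).
\end{equation}
Together with \eqref{eq:rho} and \eqref{eq:sum}, this proves \eqref{eq:star}.

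Now let $\pi'$ be the upward jump to $j$. Put $t=\Pi_{j-1}$, and let $U_<$ be the $\pi_i$-average of $U_1,\dots,U_{j-1}$. Monotonicity gives $u\ge tU_<+(1-t)U_j\ge U_<^tU_j^{1-t}$, and $\rho(u'-u)=t(U_j-U_<)$. Therefore
\[\sum_l\bigl(\pi'(l)-\pi_i(l)\bigr)\ln U_l\ \ge\ t\ln\frac{U_j}{U_<}\ \ge\ \ln\frac{U_j}{tU_<+(1-t)U_j}\ \ge\ \ln\Bigl(1+\rho\,\frac{u'-u}u\Bigr).\]
The function $(x,y)\mapsto x\ln(1+\rho x/y)$ is convex for $x\ge0$, $y>0$. Hence $P(\pi')\ge d\ln(1+\rho d/\mu)$, and \eqref{eq:upper} shows that $m$ is feasible.
\end{proof}

\subsection{Level-one inequalities}

The first inequality serves for large means.

\begin{lemma}\label{lem:blocks}
Let $w_i=\Var m_i$ and $W=V-\sum_iw_i$. Then $\sum_{i\ne j}w_iw_j\le4\max(\mu,\nu)^2\,W$.
\end{lemma}
\begin{proof}
By complementing $f$, assume $\mu\ge1/2$. Split the coordinates into two blocks. Let $g$ and $h$ be the conditional means of $f$ given each block, let $w=\Var g$, and let $g'$ be an independent copy of $g$. Resampling the first block shows that
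\[\E h^2\le\E\min(g,g')=\mu-\tfrac12\E|g-g'|.\]
Expanding $\E[g(g-\mu-w/\mu)^2]\ge0$ gives $\E(g-\mu)^3\ge w^2/\mu-\mu w$. Since $|g-g'|\le g+g'-2gg'$,
\[\E|g-g'|^3\le4Vw+2(1-2\mu)\E(g-\mu)^3+4w^2\le2w(\mu+w/\mu).\]
Cauchy--Schwarz now gives $\E|g-g'|\ge2\mu w/(\mu^2+w)$, and hence $\E g^2\,\E h^2\le\mu^3$. Let $w'$ and $w''$ be the sums of $w_i$ over the two blocks. Bessel's inequality yields $(\mu^2+w')(\mu^2+w'')\le\mu^3$, that is, $w'w''\le\mu^2W$. Average over a uniformly random split.
\end{proof}

In the rest of this subsection, sums run over the upward jumps with $d>0$, and \eqref{eq:star} refers to the upward system.

A \emph{test} is a continuous nondecreasing function $\xi:\mathbb R\to[0,1]$ equal to $1$ on $[\nu,\infty)$, together with an antiderivative $\Xi$ and constants $c_1,c_2\ge0$. Writing $\xi_z(s)=(\Xi(s+z)-\Xi(s))/z$ and $g(s)=(s-\mu)\Xi(s)$, we require
\begin{gather*}
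\xi_z(s)\le\xi_z(0)+\xi_z'(0)s+c_1s^2,\\
g(s)\ge g(0)+g'(0)s-c_2s^2,\qquad g(s)\ge g(1)+g'(1)(s-1)
\end{gather*}
for all real $s$ and all $0<z\le\nu$. A number $z\in[dR(m),\nu]$ \emph{covers} a jump if, with $x=z/d-1$,
\begin{equation}\label{eq:cover}
\nu\bigl(\xi_\nu(0)-(1+x)\xi_z(0)\bigr)\ge x\bigl(\mu+c_2+c_1V(1+x)\bigr).
\end{equation}

\begin{lemma}\label{lem:stein}
If one test provides a cover for every jump, then \eqref{eq:star} is false.
\end{lemma}
\begin{proof}
Suppose \eqref{eq:star} holds. Inequality \eqref{eq:cover} is strict for $-1<x<0$, and it is preserved when $x$ or $z$ decreases. Give the jumps with $d=0$ the value $z=0$. Within each coordinate, replace the values $z_j$ by their running maximum. Since $d$ is nondecreasing in $j$, they are still covers. Now multiply all $z$ by a common factor less than one, so that $\sum\lambda zd=V$. This makes \eqref{eq:cover} strict.

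Let $Z_i=\sum\lambda z\chi$, summed over the jumps of coordinate $i$. Then $\E Z_i=0$ and $\E Z_i(\max(Y_i,j))=z_j$, where $z_1=0$. It follows that $z_{j+1}-z_j=\Pi_j(Z_i(j+1)-Z_i(j))$, so $Z_i$ is nondecreasing. Under the jump to $j$, it therefore becomes $\max(Z_i,Z_i(j))$. This variable is dominated by $Z_i+z_j$ in the convex order, because their means agree and their quantile functions cross once.

Put $S=\mu+\sum_iZ_i$ and $\sigma^2=\Var S=\sum\lambda z^2$. Since $\Xi$ is convex,
\begin{equation}\label{eq:stein}
\E g(S)=\sum\lambda z\bigl(\E_{\pi'}\Xi(S)-\E\,\Xi(S)\bigr)\le\sum\lambda z^2\,\E\,\xi_z(S).
\end{equation}
We have $\Cov(f,S)=V$. Thus $\E[S\mid f]=f$ and $\E(S-f)^2=\sigma^2-V$. In \eqref{eq:stein}, use the two expansions at $0$ on the event $f=0$. On the event $f=1$, use $\xi_z\le1$ and the tangent to $g$ at $1$. The linear terms vanish, and $\mu g(1)+\nu g(0)=V(\mu+\nu\xi_\nu(0))$. We obtain
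\[V\bigl(\mu+\nu\xi_\nu(0)\bigr)\le\mu\sigma^2+\nu\sum\lambda z^2\xi_z(0)+(c_1\sigma^2+c_2)(\sigma^2-V).\]
Let $\langle\cdot\rangle$ denote the average over jumps with weights $\lambda zd/V$. Then $\sigma^2=V(1+\langle x\rangle)$, and the last display becomes
\[\nu\bigl\langle\xi_\nu(0)-(1+x)\xi_z(0)\bigr\rangle\le\langle x\rangle\bigl(\mu+c_2+c_1V(1+\langle x\rangle)\bigr).\]
Since $\langle x\rangle^2\le\langle x^2\rangle$, this contradicts the strict form of \eqref{eq:cover}.
\end{proof}

We use one quadratic test and one piecewise linear test.

\begin{lemma}\label{lem:quad}
For $\mu\le1/2$ there is a test with the following property. If $\Gamma(m)\ge d+\gamma$ with $\gamma>0$, then $z=d+(1-m)d/(d+\gamma)$ covers the jump, provided that
\begin{equation}\label{eq:Q}
\gamma(1+2\mu+z)\ge z^2+3\mu z+3\mu+3\mu^2+\frac{3\mu+\mu^2}\nu+\frac{3\mu(\nu-z)}\gamma.
\end{equation}
For fixed $\gamma$, the values of $z$ satisfying \eqref{eq:Q} form an interval.
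\end{lemma}
\begin{proof}
Take $\xi(s)=\min\{(s+\mu)_+^2,1\}$ and $\Xi(-\mu)=0$. We have $\xi(s)\le(s+\mu)^2$, with equality on $[0,\nu]$. So we may take $c_1=1$, and $\xi_z(0)=\mu^2+\mu z+z^2/3$. Next, $g(s)\ge-\mu^2(s+\mu)^2/3$ with equality at $0$, so we may take $c_2=\mu^2/3$. Finally, $g$ is convex on $[0,\infty)$, is at least $g(0)$ on $(-\infty,0]$, and has $g'(1)>0$. Hence it lies above its tangent at $1$.

For the stated $z$ we have $\nu-z=\gamma x$. Substitution shows that \eqref{eq:cover} is \eqref{eq:Q} multiplied by $\nu x/3$. The last assertion is convexity in $z$.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $\mu\le1/3$, $0<h\le1/4$ and $c=1/(4\nu h(1-2h))$. Suppose that every jump has $\Gamma(m)\ge d+\gamma$ and $R(m)\le1+x_*$, where
\begin{equation}\label{eq:lin}
\frac{h+\mu c}{1-h}+\mu\le\gamma,\qquad
\frac{\mu x_*}\nu\bigl(1+c(1+x_*)\bigr)\le h,\qquad 2h\le\gamma x_*.
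\end{equation}
Then \eqref{eq:star} is false.
\end{lemma}
\begin{proof}
Let $\xi$ rise linearly from $0$ at $s_0=\nu(1-2h)\ge\mu$ to $1$ at $\nu$, and let $\Xi(0)=0$. Then $g$ is convex, so $c_2=0$. For $z\ge s_0$ we have $\xi_z''\le1/(2h\nu s_0)$ almost everywhere. For $z\le s_0$ we have $0\le\xi_z\le\xi_{s_0}$, and $\xi_{s_0}$ vanishes with its derivative at $0$. So we may take $c_1=c/\nu$.

Choose $z=dR(m)$ and put $y=1-z/\nu$. Then $x\le x_*$ and $y\ge\gamma x/\nu$, and \eqref{eq:cover} reads
\[\nu h\Bigl(1-(1+x)\frac{(1-y/2h)_+^2}{1-y}\Bigr)\ge\mu x\bigl(1+c(1+x)\bigr).\]
The left side is nondecreasing in $y$, so we may set $y=\gamma x/\nu$. For $y\ge2h$, the inequality follows from the second condition in \eqref{eq:lin}.

For $y\le2h$, multiply the difference of the two sides by $(1-y)/x$. The result is a quadratic in $x$ with leading coefficient $(\mu c-\gamma/4h)\gamma/\nu\le0$. It is nonnegative at $x=0$ by the first condition, and at $x=2h\nu/\gamma\le x_*$ by the second. So it is nonnegative in between, and Lemma \ref{lem:stein} applies.
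\end{proof}

When all jumps are large, a union bound suffices.

\begin{lemma}\label{lem:union}
Suppose that every jump has $d\ge d_0$ and $\Gamma(m)\ge d+\gamma$, where $d_0,\gamma>0$ and $\mu(1/\gamma+1/d_0)\le d_0^2$. Then \eqref{eq:star} is false.
\end{lemma}
\begin{proof}
Let $\Lambda=\sum\lambda$. Let $E_i$ be the event that $m_i$ exceeds its minimum, and let $q_i=1-\Pr[E_i]$. The rates in coordinate $i$ sum to $1/q_i-1$, so $\prod_iq_i\le1/(1+\Lambda)$. By \eqref{eq:parseval}, $\Cov(f,1_{E_i})=q_i\sum\lambda d$, and hence $\Pr[f=0,E_i]=q_i\sum\lambda(1-m)$. Both sums here are over coordinate $i$. Therefore $\nu\le1/(1+\Lambda)+\sum\lambda(1-m)$. Under \eqref{eq:star}, this gives
\[\nu(1+\Lambda)\sum\lambda(1-m)\ge\nu^2\Lambda-V>\sum\lambda\bigl(\nu^2-d^2R(m)\bigr)\ge\sum\lambda(1-m)\Bigl(\nu+\frac{d\gamma}{d+\gamma}\Bigr).\]
But \eqref{eq:bessel} gives $\nu\Lambda\le\mu/d_0^2\le d_0\gamma/(d_0+\gamma)$, a contradiction.
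\end{proof}

\subsection{The four ranges of the mean}

\begin{proof}[Proof of Lemma \ref{lem:level}]
Assume both conclusions, and put $\gamma_0=4.82\mu^{5/7}$.

\medskip\noindent\emph{Range 1: $\mu\ge0.476$.}
For each $i$ with $w_i=\Var m_i>0$, take the jump $\pi'=\pi_im_i/\mu$. It has $\lambda d^2=w_i$ and $1-m=(V-w_i)/\mu$. Complete the system with small jumps in orthogonal directions; these have $d=0$. By \eqref{eq:star}, Lemma \ref{lem:gamma}(1) and Lemma \ref{lem:blocks},
\[\mu\gamma_0W<\sum_iw_i(V-w_i)\le\bigl(4\max(\mu,\nu)^2+V\bigr)W.\]
However, $\mu\gamma_0\ge4\max(\mu,\nu)^2+V$. On $[1/2,1]$ this says $\gamma_0\ge1+3\mu$, which follows from concavity and the endpoint values. On $[0.476,1/2]$ we have $\mu\gamma_0>1.349>4\nu^2+V$.

\medskip\noindent\emph{Range 2: $1/36\le\mu\le0.476$.}
From here on we use the upward system. We find covers through Lemma \ref{lem:quad}. By Lemma \ref{lem:gamma}(1), the choice $\gamma=\gamma_0$ is available for every jump. For this choice and $z=0$, inequality \eqref{eq:Q} is
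\[4.82(1+\mu-2\mu^2)\ge\mu^{2/7}(6+\mu-3\mu^2)+\tfrac3{4.82}\,\nu^2\mu^{-3/7}.\]
The left side has second derivative $-19.28$. That of the right side is at least $0.38\mu^{-17/7}-1.23\mu^{-12/7}-8.9>-12$. So it suffices to check the endpoints, where the two sides are separated by $4.92$ and $4.927$, respectively. Thus \eqref{eq:Q} holds at $z=0$ for every $\gamma\ge\gamma_0$. It remains to verify it at an upper bound for $z$.

At $z=\nu$, inequality \eqref{eq:Q} is
\[\gamma\ge1+\mu+\frac4{3\nu}-\frac{11}{3(2+\mu)}.\]
The right side is convex. It is below $0.77<\gamma_0$ at $\mu=0.08$, and below $2.55<\gamma_0$ at $\mu=0.476$. This settles $\mu\ge0.08$.

For $\mu\le0.08$, put $\Delta=\mu-1/36$ and take $\gamma=\max(\gamma_0,\gamma_*+6\Delta)$, with $\gamma_*$ as in the table. This is allowed by Lemma \ref{lem:gamma}(2) and by $\gamma_0\ge0.372+6\Delta$. The resulting $z$ is at most $z_*$.
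\[\begin{array}{c|cccc}
m&\le1/4&[1/4,1/2]&[1/2,4/5]&\ge4/5\\\hline
\gamma_*&0.372&0.47&0.549&0.618\\
z_*&0.51&0.73&0.89&35/36\\
\text{separating value}&0.58&0.83&1.06&1.22
\end{array}\]
In this range, $3\mu/\gamma_0\le0.2236+2.3\Delta$ by concavity, and $3\mu+3\mu^2+(3\mu+\mu^2)/\nu\le0.1722+6.8\Delta$ by convexity. At $z=z_*$, the left side of \eqref{eq:Q} is therefore at least $\gamma_*(19/18+z_*)+10\Delta$, and the right side is at most
\[z_*^2+z_*/12+0.1722+0.2236(35/36-z_*)+10\Delta.\]
The last row of the table separates the two constant terms. So every jump has a cover, and Lemma \ref{lem:stein} contradicts \eqref{eq:star}.

\medskip\noindent\emph{Range 3: $1/324\le\mu\le1/36$.}
Weighted AM--GM shows that
\begin{equation}\label{eq:cap}
\mu x_*^{5/2}(1+x_*)\ge0.158\quad\Longrightarrow\quad(1+x_*)m+\frac{x_*(\mu/m)^{2/5}}{1.103}\ge1.
\end{equation}
When Lemma \ref{lem:gamma}(4) applies, the conclusion gives $R(m)\le1+x_*$.

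Take $\gamma=2.55\sqrt\mu$ and $x_*=1.411(36\mu)^{-1/3}$. This $x_*$ satisfies the hypothesis of \eqref{eq:cap}. If a jump has $m\le1/5$, then part 5 of Lemma \ref{lem:gamma} shows that part 4 applies. So $R(m)\le1+x_*$ and $\Gamma-d\ge\mu+1.725\mu^{2/5}\ge\gamma$. If $m\ge1/5$, then part 3 gives $\Gamma\ge d+\gamma$, and
\[R(m)-1\le\frac{0.8}{0.2+2.38\sqrt\mu}\le0.41\mu^{-1/3}\le x_*.\]

Let $\ln h$ be affine in $\ln\mu$, with $h=0.242$ at $\mu=1/36$ and $h=0.113$ at $\mu=1/324$. In each inequality of \eqref{eq:lin}, the ratio of the left side to the right is a series of real powers of $\mu$ with positive coefficients. It is therefore convex in $\ln\mu$, and only the endpoints need checking. With left sides rounded up and right sides rounded down, they read as follows.
\[\begin{array}{c|ccc}
\mu=1/36&0.423\le0.425&0.241\le0.242&0.484\le0.59\\
\mu=1/324&0.141\le0.1416&0.112\le0.113&0.226\le0.41
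\end{array}\]
Lemma \ref{lem:lin} contradicts \eqref{eq:star}.

\medskip\noindent\emph{Range 4: $\mu\le1/324$.}
Suppose first that $k\ge1$ and $k\mu\le1/4$. By parts 3 and 5 of Lemma \ref{lem:gamma}, we may take $d_0=0.196$ and $\gamma=5.11\sqrt\mu(\sqrt\mu+0.447)$ in Lemma \ref{lem:union}. Indeed, $\mu(1/\gamma+1/d_0)$ increases with $\mu$ and is below $0.038<d_0^2$ at $\mu=1/324$.

Otherwise part 4 applies. Take $\gamma=0.143(324\mu)^{1/5}$ and $h=0.113(324\mu)^{1/5}$, and let $x_*>2$ solve $\mu x_*^{5/2}(1+x_*)=0.158$. The third condition in \eqref{eq:lin} is clear. The first two hold at $\mu=1/324$ by the computation in Range 3. They persist as $\mu$ decreases. For the first, divide by $\mu^{1/5}$. For the second, note that $\mu x_*/h$ and $\mu x_*(1+x_*)/h^2$ are constant multiples of $x_*^{-1}(1+x_*)^{-4/5}$ and $x_*^{-1/2}(1+x_*)^{2/5}$, both of which decrease as $x_*$ grows. By \eqref{eq:cap}, Lemma \ref{lem:lin} applies and again contradicts \eqref{eq:star}.
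\end{proof}

\section{Statement on AI use}

This paper, including its proofs, was produced by an AI system. The numerical comparisons are evaluations of elementary functions. They were made without running code and have not been machine-checked.

\appendix
\section{Remaining proofs}\label{app:rest}

\begin{proof}[Proof of Lemma \ref{lem:reduce}]
Add a uniform coordinate $\theta\in[0,1]$ and replace $f$ by $1\{\theta\le f\}$. This keeps the mean and, by Jensen's inequality, does not decrease $\E\Phi(Tf)$. Both sides of the theorem are continuous under $L^1$ approximation of $f$. So we may assume that $f$ depends on a finite partition of each factor. By continuity in the weights and by splitting symbols, we may further assume that each factor is finite and uniform.

Now sort $f$ along every line in direction $i$. With the other coordinates of $X$ fixed, the vector $(u_j)_j$ of noisy sections is an average of lines of $f$. It is majorized by the same average of the sorted lines, and its mean $u$ is unchanged. Hence $\sum_j\Phi(\rho u_j+\delta u)$ does not decrease. Sorting preserves monotonicity in the other directions, so one pass through the coordinates makes $f$ increasing.
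\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qary}]
By continuity, assume $0<\rho<1$. We have $\mu(G-\Phi)''(\mu)=2aL-\rho(1+a/b)$. This is nonpositive, by the trapezoid bound for $L=\int_a^bdx/x$. So $\sum_c(G-\Phi)(\mu_c)$ is largest for the uniform law on $q$ values, where it equals the stated quantity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:power}]
Let $v$ equal $b$ with probability $\mu$ and $a$ otherwise, and put $e(x)=\E(Tf-x)_+-\E(v-x)_+$. Theorem \ref{thm:ent} says that $\int_0^1e(x)\,dx/x\le0$. The standard bound $\Var Tf\le\rho^2\Var f\le\rho^2V$ says that $\int_0^1e\le0$.

The function $e$ is nonnegative outside $(a,b)$ and convex on $[a,b]$. So either it vanishes identically, or it is negative exactly on an interval. In the second case, let $c+c'x$ be the line meeting the concave function $x^{s-1}$ at the ends of that interval. Then $c,c'\ge0$ and $x^{s-1}e(x)\le(c+c'x)e(x)$. Hence
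\[\E(Tf)^s-\E v^s=s(s-1)\int_0^1x^{s-2}e(x)\,dx\le0.\qedhere\]
\end{proof}

\section{The function $\Gamma$}\label{app:gamma}

We prove Lemma \ref{lem:gamma}. Write
\[\ell(y)=\ln(1+1/y),\qquad\kappa(y)=(1+y)\ell(y),\qquad\alpha=\sqrt\mu,\qquad\beta=\sqrt m,\qquad A=k\mu.\]
Then $L=\ell(A)$, and $\ell(kx)$ has derivative $-1/(x(1+kx))$ in $x$.

\subsection{Bounds for all $m$}

Differentiating $(\beta-\sqrt x)^2\ell(kx)$ gives
\[(\beta-\alpha)^2L=\int_\mu^m\frac{(\beta-\sqrt x)\bigl(\sqrt x\,\kappa(kx)+\beta-\sqrt x\bigr)}{x(1+kx)}\,dx.\]
With $y=kx$ and $v=\sqrt x$, the ratio of this integrand to that of $N$ is
\[(1+y/m)\,\frac{v\kappa(y)+\beta-v}{\beta+v}.\]
For fixed $y$, this is monotone in $v\in[\alpha,\beta]$. Define
\[K(m,\alpha)=\inf_{y>0}\Bigl[\Bigl(1+\frac ym\Bigr)\kappa(y)+\Bigl(\frac\beta\alpha-1\Bigr)\frac ym\Bigr],\qquad K(m)=K(m,\beta).\]
Taking the smaller of the two endpoint values gives $\Gamma-d\ge(\alpha+\beta)H$, where
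\begin{equation}\label{eq:H}
H=\min\bigl\{\alpha K(m,\alpha),\ \tfrac12(\alpha+\beta)K(m)-(\beta-\alpha)\bigr\}.
\end{equation}
The function $H$ is concave in $\alpha$ and equals $\beta K(m)$ at $\alpha=\beta$. The bracket defining $K(m,\alpha)$ is convex in the variable $l=\ell(y)$. Indeed, it is a nonnegative combination of $l$, $1/(e^l-1)$, $l/(e^l-1)$ and $l/(e^l-1)^2$.

\medskip\noindent\emph{Part 1 for $m\ge1/10$.}
The derivative of $y^{2/7}\kappa(y)$ has the sign of $\ell(y)-7/(2+9y)$. This last function decreases on $(0,1/6)$, increases on $(1/6,4/3)$, and then decreases to zero. So $y^{2/7}\kappa(y)$ has one local minimum. It lies in $(0.35,0.4)$ and has value $1.3498\ldots$. The value at $y=0.032$ is $1.3407\ldots$. Hence $\kappa(y)\ge1.34y^{-2/7}$ for $y\ge0.032$.

For $m\ge1/10$, the function $(1+y/m)\kappa(y)$ is still decreasing at $y=0.032$, so its minimizer lies in this range. Minimizing $1.34(1+y/m)y^{-2/7}$ gives
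\begin{equation}\label{eq:K}
K(m)\ge2.437\,m^{-2/7}\qquad(m\ge1/10).
\end{equation}
In particular $H\ge\alpha K(m)$. Since $1+t\ge1.979t^{4/7}$ for $t>0$, we get $\Gamma-d\ge4.82\mu^{5/7}$.

\medskip\noindent\emph{Part 3.}
Let $\alpha\le1/6$ and $m\ge1/5$. By \eqref{eq:K}, the second entry of \eqref{eq:H}, multiplied by $\alpha+\beta$, is at least
\begin{equation}\label{eq:second}
2.437\alpha\beta^{3/7}+2.2\mu+0.18.
\end{equation}
This exceeds both bounds claimed in part 3.

For the first entry, note that $y^{1/3}\kappa(y)$ is increasing, because $\ell(y)-3/(1+4y)$ decreases to zero. Substituting $y=my'$ shows that $\beta^{2/3}K(m,\alpha)$ increases with $m$. So does $(\alpha+\beta)K(m,\alpha)$, because $\beta\ge2\alpha$. The one-variable convex minimization gives these lower bounds.
\[\begin{array}{c|cccccc}
(m,1/\alpha)&(\frac15,18)&(\frac15,12)&(\frac15,6)&(\frac14,6)&(\frac12,6)&(\frac45,6)\\[2pt]\hline
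\text{minimizer near}&0.018&0.025&0.042&0.048&0.075&0.098\\
K(m,\alpha)\ge&5.11&4.827&4.40&4.23&3.77&3.5
\end{array}\]
The function $K(1/5,\alpha)$ is increasing and concave in $1/\alpha$. The first column gives the second claim of part 3. Interpolating linearly between the first three columns and applying AM--GM gives
\[(\alpha+5^{-1/2})K(1/5,\alpha)\ge2.55\qquad(1/18\le\alpha\le1/6).\]

To extend this to $\alpha\le1/18$, fix $y$ and put $\beta_0=5^{-1/2}$. The bracket equals $Q+5\beta_0y/\alpha$, where $Q=(1+5y)\kappa(y)-5y$. If $y\le0.01$, then $Q\ge\kappa(y)$, and its product with $\alpha+\beta_0$ is at least $\beta_0(\sqrt Q+\sqrt{5y})^2$. This is at least $2.55$: bound $Q$ and $y$ monotonically between the successive points $0$, $0.003$, $0.005$, $0.007$, $0.01$. If $y\ge0.01$, then $Q\le324y$ fails only when $y\le0.015$, and the same estimate works between $0.01$, $0.012$, $0.0135$, $0.015$. When $Q\le324y$, the product decreases in $\alpha$ on $(0,1/18]$, so the bound at $\alpha=1/18$ applies.

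\medskip\noindent\emph{Part 2.}
Let $\gamma_*$ be the constant claimed for $m$. At $\alpha=1/6$, the last three columns and \eqref{eq:second} give $H\ge h_0:=\gamma_*/(\beta+1/6)$, and $h_0\le0.71$. By concavity and \eqref{eq:K},
\[H\ge h_0+s(\alpha-1/6)\quad\text{for }1/6\le\alpha\le\beta,\qquad s=\frac{2.437\beta^{3/7}-h_0}{\beta-1/6}\ge2.\]
Since $\alpha+1/6\le0.45$ and $\beta\ge1/2$,
\[(\alpha+\beta)H-\gamma_*\ge\Bigl(\mu-\frac1{36}\Bigr)\Bigl(\frac{2.437\beta^{3/7}}{\alpha+1/6}+s\Bigr)\ge6\Bigl(\mu-\frac1{36}\Bigr).\]

\subsection{Bounds for feasible $m$}

Put $r=m/\mu$ and $B=1+\rho d/\mu$, and define
\[N_0=\int_\mu^m\frac{m(m-x)}{x(m+kx)}\,dx,\qquad
N_1=\int_\mu^m\frac{\mu(m-x)}{x(x+A)}\,dx=\frac mk\ln\frac rB-\mu\ln B.\]
Direct integration gives $N_0+N_1=d\ln B$. Also $N\le N_0/(1+A)$. So \eqref{eq:feasible} implies
\begin{equation}\label{eq:g}
\Gamma\ge m+A+\eta,\qquad\eta=N_1/N_0.
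\end{equation}
Substitute $x=m/v$ in $N_0$ and $x=\mu v$ in $N_1$. This gives $\eta=(r-\bar v)/(r(\bar v-1))$, where $\bar v$ is the mean of the density proportional to $1/(v(v+k))$ on $[1,r]$. This mean increases with $k$ to $(r-1)/\ln r$. Hence $\eta$ decreases with $k$, and
\begin{equation}\label{eq:ginf}
\eta\ge\frac3{2r+1}.
\end{equation}
Here we used $\ln r\ge(r-1)(5r+1)/(2r(r+2))$. The difference of the two sides vanishes at $1$ and has derivative $(r-1)^3/(r^2(r+2)^2)$.

\medskip\noindent\emph{Part 1 for $m\le1/10$.}
By \eqref{eq:g} and \eqref{eq:ginf}, $\Gamma-d\ge\mu+3\mu/(0.2+\mu)$. On $[1/36,1/10]$ we have $\mu^{2/7}\ge0.35$ and $\mu^{2/7}/(0.2+\mu)\ge1.5$, which gives the claim.

\medskip\noindent\emph{Part 4.}
Suppose $A\ge1/4$. Then $A+\eta$ is at least $1/4+1/r$ for $r\le2$, and at least $1/4+1.2/r$ for $r\ge2$. In their ranges, both expressions exceed $0.91r^{-2/5}$ and $1/4$. This proves both claims.

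If $k\le1$, it suffices to bound $\eta$ at $k=1$. Put $\tau=\ln((r+1)/2)$. Then
\[1+\frac1\eta=\frac{(r-1)\tau}{M},\qquad M=r\ln\frac{2r}{r+1}-\tau.\]
The inequality $1/\eta\le1+\tau$ is equivalent to
\[\ln\frac{2r}{r+1}-\frac{\tau(r+1+\tau)}{r(2+\tau)}\ge0.\]
The left side vanishes at $r=1$ and exceeds $0.002$ at $r=50$. Its derivative has the sign of
\[\tau(1+\tau)(2+\tau)-4e^\tau-2e^{-\tau}+6=\frac23\tau^3-\sum_{j\ge4}\frac{4+2(-1)^j}{j!}\tau^j,\]
which changes sign once, from positive to negative. So $1/\eta\le1+\tau$ for $r\le50$.

For $r\ge50$, convexity of $M$ gives $M\ge0.62(r-1)$. Also $M\ge(r-1)\ln2-\tau-0.307$. Therefore
\[\frac1\eta\le\frac\tau{\ln2}+\frac{\tau(\tau+0.307)}{0.62(r-1)\ln2}-1\le1.45\tau-0.45.\]

The function $(1+\tau)r^{-2/5}$ is unimodal, with maximum $1.102\ldots$ near $r=4.8$. The function $(1.45\tau-0.45)r^{-2/5}$ is below $1$ at $r=50$ and decreases afterwards. This proves the first claim. For $\mu\le1/324$ we have $\tau\le\ln(1/\mu)-0.69$. Hence
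\[1/\eta\le1.45\bigl(\ln(1/\mu)-1\bigr)\le2.19\mu^{-1/5},\]
which proves the second.

\medskip\noindent\emph{Part 5.}
Feasibility says that $F(m):=Ld^2+(1-m)N-d\ln B\ge0$. Partial fractions and integration by parts give
\[F(m)=m\int_\mu^m\ell(kx)\,dx-\mu dL-N_1.\]
Thus $F(\mu)=F'(\mu)=0$, and
\[mF''(m)=m\Bigl(2\ell(km)-\frac1{1+km}\Bigr)-\frac\mu{m+A}.\]
This expression increases with $m$, because $\ell(km)\ge y+y^2/2$ for $y=1/(1+km)$. So $F$ is first concave and then convex, and it suffices to prove $F(1/5)<0$.

Let $I(y)=\int_0^y\ell=\Phi(1+y)-\Phi(y)$. At $m=1/5$ we have $\ln B=\ell(5A)-\ell(k)$ and $r/B=(1+k)/(1+5A)$. Using $\mu\le1/36$, we get
\[5kF(1/5)\le\varphi(k)+\psi(A)-5A\ell(k),\]
where
\[\varphi(k)=I(k/5)-\ln(1+k),\qquad\psi(A)=I(5A)-I(A)-\tfrac{31}{36}A\ell(A).\]
The function $\varphi$ decreases for $k\ge1$, since $\ell(y)\le(y(1+y))^{-1/2}$. Two differentiations show that $\psi$ is concave on $(0,1/4]$.

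Let $k\in[k_-,k_+]$ and put $A_+=k_+/36$, so that $A\le A_+$. In each column below, $\psi'(A_+)\ge5\ell(k_+)+0.1$. Hence $5kF(1/5)$ is at most the sum of the last two entries, which is negative.
{\small
\[\begin{array}{c|cccccccc}
k_-&1&1.25&1.6&2.25&3&4&5.5&7\\
k_+&1.25&1.6&2.25&3&4&5.5&7&9\\\hline
\varphi(k_-)\le&-.152&-.185&-.224&-.280&-.327&-.372&-.418&-.449\\
\psi(A_+)-5A_+\ell(k_+)\le&.137&.168&.216&.261&.309&.363&.403&.443
\end{array}\]}

For $k\ge9$, the same derivative bound lets us replace $A$ by $1/4$, and $\psi(1/4)<0.574$. Jensen's inequality gives $I(y)\le1+\ln(y+1/2)$, so $\varphi(k)\le-0.609+1.5\ell(k)$. Hence $5kF(1/5)\le-0.035+\ell(9)/4<0$. \qed

\end{document}
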